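\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title{Smoothing almost regular Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\Sc}{\operatorname{Scal}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\begin{abstract}
We construct smooth Riemannian metrics from the distance function of an Alexandrov space of curvature $\ge\kappa$ and dimension $n\ge3$. They converge to the given metric on its almost regular part, and the amount by which their sectional curvature falls below $\kappa$ tends to zero in $L^q$ for some $q>1$. The sharp lower bound for the scalar curvature is kept at every point, up to an error tending to zero. As an application, a positively curved Alexandrov space with only small singularities carries a smooth metric of positive scalar curvature.
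\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be an $n$-dimensional Alexandrov space of curvature $\ge\kappa$, and let $\mathcal R_X(\delta)$ be its $\delta$-regular part, that is, the set of $(n,\delta)$-strained points. This set is open and of full measure, but the singular points of $X$ may be dense in it.

Mitsuishi and Yamaguchi \cite{MY} proved that the Lipschitz homotopy type of $X$ is stable under noncollapsing convergence. Uniform Lipschitz constants were found in \cite{FMY}, and Lebedeva \cite{Leb} has now proved bi-Lipschitz stability. We turn to a question left untouched by these results. The gluing theorem of \cite{MY} uses the fact, due to Kuwae, Machigashira and Shioya \cite{KMS}, that compact parts of $\mathcal R_X(\delta)$ are almost isometric to parts of smooth Riemannian manifolds. That approximation forgets $\kappa$. The smoothing problem asks whether $X$ can be approximated by smooth metrics which keep the curvature bound (see \cite{Pet2}, \cite{LMPS}). By Kapovitch \cite{Kap}, some restriction on the singularities is necessary, even if $X$ is a topological sphere.

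The answer is classical for surfaces. It is also known for two-sided curvature bounds \cite{Nik}, for three-dimensional polyhedral manifolds \cite{LMPS}, and for $C^1$ metrics with a distributional lower bound \cite{EKOV}. We prove an integral form and a weak pointwise form of it in all dimensions, assuming only that the singularities are small.

The symbol $\tau(\delta)$ stands for positive functions, depending only on $n$, which tend to $0$ with $\delta$. For a Riemannian metric $g$, let $\underline K_g(p)$ be the least sectional curvature at $p$. Our main result is the following.

\begin{thm}\label{thm:main}
For each $n\ge3$ there are $\delta_n>0$ and $q>1$ with the following property. Let $X$ be an $n$-dimensional Alexandrov space of curvature $\ge\kappa$, let $\delta\le\delta_n$, and let $U$ be an open set with compact closure in $\mathcal R_X(\delta)$. Then $U$ has a smooth structure and smooth Riemannian metrics $g_j$ such that:
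\begin{enumerate}
\item every point has a neighborhood $V$ on which the distances of $g_j$ converge uniformly to that of $X$, and for large $j$ there are $(1+\tau(\delta))$-bi-Lipschitz open embeddings $(V,g_j)\to X$ converging to the inclusion; moreover $\vol_{g_j}\to\Hn$ weakly;
\item $\displaystyle\lim_{j\to\infty}\int_U(\kappa-\underline K_{g_j})_+^q\,d\vol_{g_j}=0$;
\item for some numbers $\eta_j\to0$, at every point of $U$,
\[
\underline K_{g_j}\ge\kappa-\tau(\delta)\bigl(\Sc_{g_j}-n(n-1)\kappa\bigr)-\eta_j,
\qquad \Sc_{g_j}\ge n(n-1)\kappa-\eta_j .
\]
\end{enumerate}
\end{thm}

Note that $\delta$ stays fixed as $j\to\infty$. We do not prove the pointwise inequality $\underline K_{g_j}\ge\kappa-\eta_j$, so the theorem falls short of a full solution of the smoothing problem.

When $X$ is compact and $X=\mathcal R_X(\delta_n)$, we may take $U=X$. Then the theory of scalar curvature of closed manifolds applies to $X$.

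\begin{cor}\label{cor:psc}
Let $X=\mathcal R_X(\delta_n)$ be compact, of dimension $n\ge3$ and curvature $\ge\kappa$, with the smooth structure of Theorem \ref{thm:main}.
\begin{enumerate}
\item If $\kappa>0$, then $X$ admits a metric of positive scalar curvature. If in addition $X$ is spin, its $\hat A$-genus and its $\alpha$-invariant vanish.
\item If $\kappa\le0$, then the Yamabe invariant of $X$ is at least $n(n-1)\kappa\,\Hn(X)^{2/n}$.
\end{enumerate}
\end{cor}

Two other results are close to ours. Lebedeva and Petrunin \cite{LP} proved weak convergence of curvature tensors when a smoothing with a lower curvature bound is given. The preprint \cite{OAI} characterizes Alexandrov spaces by Gigli's distributional sectional curvature. We use neither.

\vspace{1em}\noindent
{\bf Organization}.
In Section \ref{sec:pre} we linearize triangle comparison, with an error of higher order than the deviation from flatness. In Section \ref{sec:point} we construct $g_j$ and prove part (3) of Theorem \ref{thm:main}. The passage from scale to scale follows Reifenberg's method, used for metric spaces in \cite{CC} and \cite{FIKLN}, and the formula for the metric is the quadratic form of Schoenberg \cite{Sch}. In Section \ref{sec:int} we prove part (2). Section \ref{sec:conv} contains the proofs of part (1) and Corollary \ref{cor:psc}.

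\section{Preliminaries}\label{sec:pre}

The distance in $X$ is written $|xy|$, and the Euclidean distance $|x-y|$. The positive constants $c,C$ and those in $O(\cdot)$ depend only on $n$. A constant $C_X$ may also depend on $X$, $U$ and the initial choices, but not on $j$. An estimate \emph{at scale $s$} is one made after rescaling $X$ and the coordinates so that $s=1$.

\subsection{Alexandrov spaces}
We refer to \cite{BGP} for strainers, triangle and volume comparison, and the first variation formula. A point is \emph{regular} if its tangent cone is $\R^n$. Regular points are dense, and a minimal geodesic between regular points consists of regular points \cite{Pet1}.

Let $m$ be a midpoint of $y$ and $y'$, and let the triangle $yy'z$ have diameter $\le\ell$, with $|\kappa|\ell^2$ small. Triangle comparison and the expansion of the model metric in normal coordinates give
\begin{equation}\label{eq:median}
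|zm|^2\ge\tfrac12|zy|^2+\tfrac12|zy'|^2-\tfrac14|yy'|^2+\tfrac\kappa3\Delta^2-C\kappa^2\ell^6 .
\end{equation}
Here $\Delta$ is the area of the Euclidean triangle with the same side lengths. By Heron's formula, $\Delta^2$ is a polynomial in their squares.

\begin{thm}[\cite{KMS}]\label{thm:KMS}
For small $\delta$, every compact subset of $\mathcal R_X(\delta)$ lies in the image of a locally $(1+\tau(\delta))$-bi-Lipschitz open embedding $\iota:(M,g_*)\to X$ of a smooth Riemannian manifold.
\end{thm}

We apply this to a compact neighborhood of $\overline U$, in which all our arguments take place. After renaming $\tau(\delta)$ as $\delta$, we fix $r_0>0$ such that $|\kappa|r_0^2\le\delta$ and every ball $B(x,r_0)$ under consideration is $(1+\delta)$-bi-Lipschitz to an open subset of $\R^n$.

\subsection{Flatness and charts}
For $r\le r_0$, put
\[
\e(x,r)=|\kappa|r^2+\inf_{\Phi}\ \sup_{y,z\in B(x,r)}r^{-2}\bigl||yz|^2-|\Phi y-\Phi z|^2\bigr|,
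\]
where $\Phi$ runs over all maps $B(x,r)\to\R^n$. Then $\e(x,r)\le C\delta$.

\begin{defn}\upshape
For an open embedding $F$ of a subset of $X$ into $\R^n$, let
\[
h(y,z)=|yz|^2-|Fy-Fz|^2.
\]
We call $F$ an \emph{$a$-chart} if $|h(y,z)-h(y',z)|\le a|yy'|(|yz|+|y'z|)$ for all $y,y',z$.
\end{defn}

In an $a$-chart, $|h(y,z)|\le a|yz|^2$, and $\Hn$ has density $1+O(a)$. We often identify points with their images under $F$.

We say that $x_0,\dots,x_n\in B(x,r/10)$ form a \emph{fat simplex} if there is a Euclidean simplex $A_0\dots A_n$ with the same edge lengths and with inradius at least $r/(100n)$. Such points exist. They determine $F(z)\in\R^n$ and $\varphi(z)\in\R$ by the equations
\begin{equation}\label{eq:chart}
|zx_i|^2=|Fz-A_i|^2+\varphi(z),\qquad 0\le i\le n.
\end{equation}

\begin{lem}\label{lem:chart}
The map $F$ is a $C\e(x,r)$-chart on $B(x,r/10)$. In particular, $\e(y,s)\le C\e(x,r)$ if $|xy|+s\le r/10$.
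\end{lem}

\begin{proof}
Let $r=1$, take $\e$ slightly larger than $\e(x,1)$, and choose $\Phi$ with error $\le\e$. After a rigid motion, $F=\Phi+O(\e)$. Comparing $\Phi$ in the same way with a $(1+\delta)$-bi-Lipschitz chart, we see that its image is $C\delta$-dense in $B(\Phi x,0.9)$.

Let $z\in B(x,1/3)$ be regular. Put $e_y=\Phi y-\Phi z$, and let $v_y\in T_zX$ be the vector of length $|zy|$ tangent to any minimal geodesic to $y$. Hinge comparison gives
\[
\langle v_y,v_{y'}\rangle\le\langle e_y,e_{y'}\rangle+C\e .
\]
Choose $y_0,\dots,y_n$ so that the $e_{y_i}$ are close to the vertices of a regular simplex of radius $1/2$ about $0$. Then $\sum t_ie_{y_i}=0$ with $c\le t_i\le1$. Since $|\sum t_iv_{y_i}|^2\ge0$, the inequalities for the pairs $y_i,y_k$ are equalities up to $C\e$. Hence there is a linear isometry $I_z:T_zX\to\R^n$ with $I_zv_{y_i}=e_{y_i}+O(\e)$. For any $y$ we now have $\langle I_zv_y-e_y,e_{y_i}\rangle\le C\e$ for all $i$, and therefore
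\begin{equation}\label{eq:log}
I_zv_y=Fy-Fz+O(\e).
\end{equation}

Let $z_t$ be a unit speed minimal geodesic of regular points in $B(x,1/3)$, and put $u(t)=I_{z_t}\dot z_t$. By the first variation formula,
\[
\tfrac{d^+}{dt}|z_ty|^2=-2\langle u(t),Fy-Fz_t\rangle+O(\e).
\]
Taking $y=x_i$ gives $\frac{d}{dt}Fz_t=u(t)+O(\e)$. For $t'>t$, \eqref{eq:log} also gives $Fz_{t'}-Fz_t=(t'-t)u(t')+O(\e)$. As $|z_ty|^2$ is $(2+C\e)$-concave in $t$, it follows that
\[
\langle u(t')-u(t),Fy-Fz_t\rangle\ge-C\e\quad\text{for all }y.
\]
Thus $u(t')=u(t)+O(\e)$. By integration, the error in \eqref{eq:log} improves to $O(\e|zy|)$ for regular points $z\in B(x,1/5)$ and $y\in B(x,1/10)$. Consequently $\frac d{dt}h(z_t,y)=O(\e|z_ty|)$ along minimal geodesics between regular points of $B(x,1/10)$. Integrating again and using density, we get the required inequality. The map $F$ is open by invariance of domain.
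\end{proof}

\subsection{Linearized comparison}
For a symmetric $2$-tensor $\gamma$ on a domain of $\R^n$, let
\[
R_\gamma(v,w)=\pa_v\pa_w\gamma(v,w)-\tfrac12\pa_v^2\gamma(w,w)-\tfrac12\pa_w^2\gamma(v,v).
\]
This is the linearization of sectional curvature at the Euclidean metric $g_E$. It vanishes on Lie derivatives $\mathcal L_\xi g_E$. Also put
\[
h_\gamma(y,z)=\int_0^1\gamma_{y+t(z-y)}(z-y,z-y)\,dt .
\]

\begin{lem}\label{lem:linear}
Suppose that the image of an $a$-chart contains $B(0,200)$, where $a>0$ is small and $|\kappa|\le a$. Then there is a smooth $\gamma$ on $B(0,10)$ such that
\[
h=h_\gamma+O(a^{1.1}),\qquad R_\gamma(v,w)\ge\kappa-Ca^{1.1}
\]
there, for all orthonormal $v,w$.
\end{lem}

\begin{proof}
Consider a coordinate parallelogram with center $p$ and sides $v,w$ of length $\le\ell\le20$. Let $m,m'$ be midpoints in $X$ of its two pairs of opposite vertices. Then $|m-p|\le C\sqrt a\,\ell$, and \eqref{eq:median} gives $|m-z|^2\ge|p-z|^2-Ca\ell^2$ whenever $|z-p|=\ell$. Taking $z-p$ in the direction of $m-p$, we find $|m-p|\le Ca\ell$. The same holds for $m'$, so $|mm'|\le Ca\ell$.

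Apply \eqref{eq:median} to the first diagonal and each remaining vertex, and then to the second diagonal and the point $m$. Adding, we obtain
\[
\sum(\text{diagonals})^2-\sum(\text{sides})^2\ge\tfrac\kappa3|v\wedge w|^2-Ca^2\ell^2 .
\]
The Euclidean parts of the left side cancel, so this is a linear inequality for $h$.

Put $t=a^{1/10}$, and let $Q(p,v)$ be the mollification of $h(p-\frac v2,p+\frac v2)$ in $p$ at scale $t$. It differs from that function by $O(at)$, and $|\pa_p^kQ|\le Cat^{-k}|v|^2$ for $k\le3$. Averaging the last inequality gives
\begin{equation}\label{eq:par}
\begin{split}
Q(p,v+w)+Q(p,v-w)&-\sum_\pm Q(p\pm\tfrac w2,v)-\sum_\pm Q(p\pm\tfrac v2,w)\\
&\ge\tfrac\kappa3|v\wedge w|^2-Ca^2\ell^2 .
\end{split}
\end{equation}
For $v=w$ the left side is $\le0$ by the triangle inequality. Hence
\begin{equation}\label{eq:add}
Q(p,2v)=2Q(p+\tfrac v2,v)+2Q(p-\tfrac v2,v)+O(a^2|v|^2).
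\end{equation}

Now fix $p$ and let $|v|,|w|\le Ca$. The shifts of the base point in \eqref{eq:par} and \eqref{eq:add} cost $O(a^4)$. Using \eqref{eq:par} for $(v,w)$ and for $(v+w,v-w)$, we see that $Q(p,\cdot)$ satisfies the parallelogram law up to $O(a^4)$. Therefore
\[
P(v,w)=\tfrac14\bigl(Q(p,v+w)-Q(p,v-w)\bigr)
\]
is midpoint affine in each variable up to $O(a^4)$. A bounded function on an interval with second differences at most $\lambda$ in absolute value is within $\lambda$ of its affine interpolant, since the supremum $D$ of the deviation satisfies $2D\le D+\lambda$. So $P$ is within $O(a^4)$ of the symmetric bilinear form $\gamma_p$ defined on the standard basis by $\gamma_p(e_i,e_k)=a^{-2}P(ae_i,ae_k)$. Thus $|\pa^k\gamma|\le Cat^{-k}$ for $k\le3$, and $Q(p,v)=\gamma_p(v,v)+O(a^4)$ for $|v|\le a$.

For $|v|\ge a$, use \eqref{eq:add} to bisect the segment until its pieces have length between $a/2$ and $a$. This gives
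\begin{equation}\label{eq:xray}
|Q(p,v)-h_\gamma(p-\tfrac v2,p+\tfrac v2)|\le C(a^2|\log a|+a^2/t)|v|^2\le Cat^9|v|^2 .
\end{equation}
The first assertion follows, being trivial for $|v|<a$.

Finally take $\ell=t^4$ and orthonormal $v,w$, and insert \eqref{eq:xray} into \eqref{eq:par} for $\ell v,\ell w$. We have
\[
h_\gamma(p-\tfrac u2,p+\tfrac u2)=\gamma_p(u,u)+\tfrac1{24}\pa_u^2\gamma_p(u,u)+O(at^{-3}|u|^5).
\]
So the left side of \eqref{eq:par} is $\frac13\ell^4R_\gamma(v,w)+O(at^{-3}\ell^5+at^9\ell^2)$. Dividing by $\ell^4$, we get $R_\gamma(v,w)\ge\kappa-Cat$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} (pointwise estimate)}\label{sec:point}

\subsection*{Setting and strategy}
Fix a smooth $\rho:\R\to[0,1]$ equal to $1$ on $(-\infty,25]$ and to $0$ on $[36,\infty)$. Take $s_0\ll r_0$ so small that $g_*$ is $\delta$-close to $g_E$ in $C^{20}$ in normal coordinates at scale $s_0$. Put
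\[
s_j=2^{-j}s_0,\qquad \Lambda=2^{13},\qquad \e_j(y)=\e(y,\Lambda s_j).
\]
For $p\in M$ we define probability measures $\mu_p^j$ on $X$, proportional to $\rho(f_p^j/s_j^2)\Hn$. Here $f_p^0$ is the squared $g_*$-distance from $p$, transferred by $\iota$, and
\[
f_p^j(y)=\int|yz|^2\,d\mu_p^{j-1}(z)-\frac12\iint|zz'|^2\,d\mu_p^{j-1}(z)\,d\mu_p^{j-1}(z').
\]
The densities depend smoothly on $p$. So we get smooth tensors on $M$ by setting
\[
\hat g_j(v,v)=-\frac12\iint|yz|^2\,d(\pa_v\mu^j)(y)\,d(\pa_v\mu^j)(z).
\]
In a chart, let $b_j(p)=\int y\,d\mu_p^j(y)$. Writing $|yz|^2=|y-z|^2+h(y,z)$, we find
\begin{align}
f_p^j(y)&=|y-b_{j-1}(p)|^2+E_j,&
E_j&=\int h(y,\cdot)\,d\mu_p^{j-1}-\frac12\iint h\,d\mu_p^{j-1}d\mu_p^{j-1},\label{eq:E}\\
\hat g_j&=|db_j|^2+H_j,&
H_j(v,v)&=-\frac12\iint h\,d(\pa_v\mu^j)\,d(\pa_v\mu^j).\label{eq:H}
\end{align}

The curvature of $\hat g_j$ will be $\ge\kappa$ up to an error $\e_j^{1.1}s_j^{-2}$. On the other hand, a deviation from flatness produces positive scalar curvature at the larger scales. We therefore mix $\hat g_j$ with its predecessors, so that this gain absorbs the error. There are three steps.

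\subsection*{Step 1}
Let $\rho_j$ be the probability density on $\R^n$ proportional to $\rho(|y|^2/s_j^2)$. Given a chart of $X$ and a coordinate $b$ on $M$, we call $\mu^j$ \emph{$a$-standard} if it is supported in $B(b,7s_j)$ and, at scale $s_j$, its $\Hn$-density is within $a$ of $\rho_j(y-b)$ in the $C^{10}$ norm in $b$, uniformly in $y$.

\begin{lem}\label{lem:tower}
After shrinking $M$, there is an open topological embedding $\pi:M\to X$, whose image contains $\overline U$, with the following property. Let $F$ be an $a$-chart, $a\le C\delta$, whose image contains $B(0,2r)$, where $r\ge100s_j$ and $j\ge1$. Then on $(F\pi)^{-1}B(0,r)$:
\begin{enumerate}
\item $b_{j-1}$ and $b_j$ are smooth coordinates, and $\mu^j$ is $Ca$-standard in both;
\item at scale $s_j$, $b_j\circ b_{j-1}^{-1}=\mathrm{id}+O(a)$ in $C^{10}$, and $b_j=F\pi+O(a)$;
\item in the coordinate $b_j$ at scale $s_j$, both $\hat g_{j-1}$ and $\hat g_j$ are $g_E+O(a)$ in $C^9$.
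\end{enumerate}
\end{lem}

\begin{proof}
We show by induction that near each $x$ there is a $(1+C\delta)$-bi-Lipschitz chart for which $b_j$ is a diffeomorphism onto $B(Fx,30s_j)$ from an open set containing all $p$ with $\operatorname{supp}\mu_p^j\cap B(x,20s_j)\ne\emptyset$, and $\mu^j$ is $C_1\delta$-standard in $b_j$. For $j=0$, use normal coordinates of $g_*$.

Assume this for $j-1$. At scale $s_{j-1}$, any two such charts differ on bounded sets by a rigid motion and an error $O(\delta)$. So their maps $b_{j-1}$ differ by that motion and an error $O(\delta)$ in $C^{10}$. Hence $b_{j-1}$ is a local coordinate for the given chart $F$ too, and $\mu^{j-1}$ is $1$-standard in it if $\delta$ is small. It is injective, because points with the same image have nearby supports.

By \eqref{eq:E}, at scale $s_j$ we have $E_j=O(a)$ in $C^{10}$ with respect to $b_{j-1}$, as long as $|y-b_{j-1}|\le40s_j$. For all other $y\in X$, the definition gives $f_p^j(y)>36s_j^2$. Thus $\mu^j$ is $Ca$-standard in $b_{j-1}$, with $C$ independent of $C_1$. Since $\rho_j$ is even, $b_j\circ b_{j-1}^{-1}=\mathrm{id}+O(a)$. This closes the induction and proves (1). Assertion (3) follows from \eqref{eq:H}.

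The maps $F^{-1}b_j$ converge uniformly to a map $\pi$, independent of $F$, and summing the displacements gives (2). Each map $b_j\circ b_{j-1}^{-1}$ multiplies small distances by at least $1-C\delta>1/2$, whereas $\pi(p)=\pi(p')$ implies $|b_j(p)-b_j(p')|\le C\delta s_j$ for all $j$. So $\pi$ is injective, hence open. It is $Cs_0$-close to $\iota$, so its image contains $\overline U$.
\end{proof}

From now on we identify $M$ with its image under $\pi$. This defines the smooth structure on $U$.

\subsection*{Step 2}
We estimate the curvature at a single scale.

\begin{prop}\label{prop:one}
Let $j\ge1$ and $|py|\le s_j$. Then
\begin{equation}\label{eq:one}
\underline K_{\hat g_j}(p)\ge\kappa-C\e_j(y)^{1.1}s_j^{-2}.
\end{equation}
For a suitable $C$, the number
\[
Z_j=\Sc_{\hat g_j}(p)-n(n-1)\kappa+C\e_j(y)^{1.1}s_j^{-2}
\]
is nonnegative, and for every $\nu\in(0,1)$ there is $C_\nu=C(n,\nu)$ such that
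\begin{equation}\label{eq:gain}
\e(y,s_j)\le C\nu\,\e_j(y)+C_\nu s_j^2(Z_j+|\kappa|).
\end{equation}
\end{prop}

\begin{proof}
Work at scale $s_j$, in a chart given by Lemma \ref{lem:chart} for $B(y,\Lambda s_j)$ with $Fy=0$. Put $a=C\e_j(y)$, which we may assume positive, and let $\gamma$ be given by Lemma \ref{lem:linear}. In the coordinate $b=b_j$, replace $h$ by $h_\gamma$ and $\mu^j$ by $\rho_j(\cdot-b)\,dx$ in \eqref{eq:H}. This changes $H_j$ by $O(a^{1.1})$ in $C^2$. Now integrate by parts. With $u=z-x$, the derivative $\pa_{x_i}\pa_{z_k}h_\gamma(x,z)$ is the integral over $t\in[0,1]$ of
\[
-2\gamma_{ik}+2(1-t)\pa_i\gamma(e_k,u)-2t\,\pa_k\gamma(e_i,u)+t(1-t)\pa_i\pa_k\gamma(u,u),
\]
evaluated at $x+tu$. After averaging in $x$ and $z$, the derivatives of $\gamma$ become derivatives in $b$. Hence
\[
H_j=\psi*\gamma+\mathcal L_\xi g_E+O(a^{1.1})\quad\text{in }C^2
\]
for some vector field $\xi$. Here $\psi$ is the density of $(1-t)x+tz$, where $x,z$ are independent with density $\rho_j$ and $t$ is uniform in $[0,1]$. Note that $\psi\ge c$ on $B(0,4)$. Since $H_j=O(a)$ in $C^2$, the sectional curvature of $\hat g_j$ is $\psi*R_\gamma+O(a^{1.1})$. This proves \eqref{eq:one} and $Z_j\ge0$.

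A curvature tensor with nonnegative sectional curvature has norm at most $C$ times its scalar curvature. So the linearized curvature tensor of $\gamma$ has $L^1$ norm at most $C(Z_j+|\kappa|)$ on $B(b(p),4)$. Let $\gamma'$ be the mollification of $\gamma$ at scale $\nu$. Its linearized curvature is at most $C_\nu(Z_j+|\kappa|)$ on $B(b(p),3)$. In linearized normal coordinates, a metric perturbation is a double radial integral of its curvature. Thus on this ball
\[
|\gamma'-\mathcal L_{\xi'}g_E|\le C_\nu(Z_j+|\kappa|)
\]
for some $\xi'$. As $h$ is $Ca$-Lipschitz, $h=h_{\gamma'}+O(\nu a+a^{1.1})$. Therefore
\[
|h(x,z)-2\langle z-x,\xi'(z)-\xi'(x)\rangle|\le D:=C\nu a+C_\nu(Z_j+|\kappa|),
\]
where we have enlarged the constant in $Z_j$ so that $Z_j\ge a^{1.1}$.

If $D\ge a$, then \eqref{eq:gain} follows from Lemma \ref{lem:chart}. Otherwise $\langle z-x,\xi'(z)-\xi'(x)\rangle=O(a)$ for all $x,z$. So $\xi'=O(a)$ after subtracting an infinitesimal rigid motion. The map $\Phi=F+\xi'\circ F$ then has error $O(D+a^2)$ on $B(y,s_j)$, which proves \eqref{eq:gain}.
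\end{proof}

\subsection*{Step 3}
Let $w=w(n)\in(0,1/4)$ be small, and define
\[
g_1=\hat g_1,\qquad g_j=(1-w)\hat g_j+w\,g_{j-1}.
\]
Thus $g_J=\sum_{j\le J}\omega_j\hat g_j$, where $\sum\omega_j=1$ and $\frac12w^{J-j}\le\omega_j\le w^{J-j}$. The smallness of $w$ is used just below and in Lemma \ref{lem:split}, both times against constants independent of $w$. Put
\[
\theta=\sqrt w/4,\qquad \alpha_j(y)=\sum_{i=1}^j\theta^{j-i}\e_i(y).
\]

Let $|py|\le s_j$. For $i\le j$, let $a_i$ be the norm of the $2$-jet of $g_i-\hat g_i$ at $p$, measured with $\hat g_i$ at scale $s_i$. By Lemma \ref{lem:tower}, $a_i\le Cw(a_{i-1}+\e_i(y))$, and we require $Cw\le\theta$. Then in the coordinate of Proposition \ref{prop:one}, the $2$-jets at $p$ satisfy
\begin{equation}\label{eq:jets}
g_{j-1},\ g_j,\ \hat g_j=g_E+O(\alpha_j(y))\quad\text{at scale }s_j.
\end{equation}
It follows that, for every tangent plane at $p$,
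\begin{equation}\label{eq:mix}
K_{g_j}=(1-w)K_{\hat g_j}+wK_{g_{j-1}}+O(\alpha_j(y)^2s_j^{-2}).
\end{equation}
The same formula holds for scalar curvature.

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Take $y=p$, and write $o(1)$ for terms tending to $0$ uniformly as $J\to\infty$. Put
\[
N'=\sum_{j\le J}w^{J-j}\e_j^{1.1}s_j^{-2},\qquad S=\Sc_{g_J}-n(n-1)\kappa .
\]
By the Cauchy--Schwarz inequality, $\alpha_j^2\le2\sum_{i\le j}(w/8)^{j-i}\e_i^2$. Hence $\sum_jw^{J-j}\alpha_j^2s_j^{-2}\le CN'$. Iterating \eqref{eq:mix} and using \eqref{eq:one}, we get
\begin{equation}\label{eq:sum}
\underline K_{g_J}\ge\kappa-CN',\qquad \sum_j\omega_jZ_j\le S+CN'.
\end{equation}

Note that $\e(p,s_j)=\e_{j+13}(p)$. Choose $\nu=\nu(n)$ small and then $A=A(n)$ large. By \eqref{eq:gain}, the numbers $e_j=(\e_js_j^{-2}-A|\kappa|)_+$ satisfy
\[
e_{j+13}\le\tfrac12w^{13}e_j+CZ_j.
\]
Multiply by $w^{J-j-13}$ and sum over $j\le J-13$. For $N=\sum_{j\le J}w^{J-j}e_j$, this gives
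\[
N\le C\sum_j\omega_jZ_j+o(1).
\]
According as $\e_js_j^{-2}$ is larger or smaller than $2A|\kappa|$, the number $\e_j^{1.1}s_j^{-2}$ is at most $C\delta^{0.1}e_j$ or $C_Xs_j^{0.2}$. So $N'\le C\delta^{0.1}N+o(1)$. For small $\delta$, we conclude from \eqref{eq:sum} that
\[
0\le N\le CS+o(1),\qquad \underline K_{g_J}\ge\kappa-C\delta^{0.1}N-o(1).
\]
These imply both assertions.
\end{proof}

\section{Proof of Theorem \ref{thm:main} (integral estimate)}\label{sec:int}

Along a singular edge of codimension two, the error in \eqref{eq:one} has size $s_j^{-2}$ on a set of volume $s_j^2$, so its integral does not tend to zero. We show that at most such places $g_j$ is nearly the product of $\R^{n-2}$ and a surface. There the scalar curvature bound controls all sectional curvatures.

We begin with the average size of $\e$. Throughout, $U$ may be replaced by a slightly larger open set.

\begin{lem}\label{lem:mean}
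For every $\beta\in(0,1)$, if $\delta\le\delta(n,\beta)$, then $\int_U\alpha_j\,d\Hn\le C_Xs_j^{2-\beta}$.
\end{lem}

\begin{proof}
Let $L$ be a large power of $2$, and let $s=s_j$ be small. For a point $z$, take the chart of Lemma \ref{lem:chart} for $B(z,\Lambda Ls)$ and put $a=\e(z,\Lambda Ls)$. Then $\e_j\le Ca$ on $B(z,4Ls)$ and $|\kappa|s^2\le aL^{-2}$. In the coordinate $b_j$ we have $H_j=O(a)$ and
\[
\Sc_{\hat g_j}=\operatorname{div}\operatorname{div}H_j-\Delta\operatorname{tr}H_j+O(a^2s^{-2}).
\]
Integrate this against a cut-off function at scale $Ls$, integrate by parts twice, and use the lower bound \eqref{eq:one}. We find that the mean of $s^2(Z_j+|\kappa|)$ over $y\in B(z,Ls)$, with $p=b_j^{-1}(Fy)$, is at most $C(L^{-2}+\delta^{0.1})a$. By \eqref{eq:gain}, the mean of $(\e(y,s)-C\nu\e(y,\Lambda s))_+$ over this ball is at most $C_\nu(L^{-2}+\delta^{0.1})a$.

Let $I(s)$ be the integral of $\e(\cdot,s)$ over the $s$-neighborhood of $U$. Integrating over $z$, we obtain
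\[
I(s)\le C\nu I(\Lambda s)+C_\nu(L^{-2}+\delta^{0.1})I(\Lambda Ls).
\]
Choose $\nu$ with $C\nu\Lambda^2\le1/2$, then $L$ with $4C_\nu\Lambda^2L^{-\beta}\le1$, and then $\delta$ with $\delta^{0.1}\le L^{-2}$. By induction, $I(s_j)\le C_Xs_j^{2-\beta}$. The lemma follows since $\theta\le1/8$.
\end{proof}

Let $1\le l\le n-2$. We call $y$ \emph{$(l,\eta,R)$-split} if it has an $(l,1/(100n))$-strainer $\{(a_i,a_i')\}$ of length $\ge R$ with $\tilde\angle a_iya_i'>\pi-\eta$ for all $i$.

\begin{lem}\label{lem:split}
Let $y$ be $(l,\eta,R)$-split, with $\eta$ small, $R\le s_1$ and $s_J\le\eta^3R$. Let $k$ be the integer part of $\frac1{10}\log_2(1/\eta)$. Then at every $p$ with $|py|\le s_J$:
\begin{enumerate}
\item $s_J^2|\Rm_{g_J}(\cdot,\cdot)v|\le C\eta^{1/10}|v|$ for all $v$ in an $l$-dimensional subspace of $T_pM$;
\item the function $\sum_{J-k<j\le J}\omega_j\int|a_1z|\,d\mu^j(z)$ has $g_J$-gradient of norm at most $1+C\eta^{1/10}$.
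\end{enumerate}
\end{lem}

\begin{proof}
Put $r=\Lambda s_{J-2k}\le C\eta^2R$ and $\lambda=\eta^{1/2}$. Note that $\eta r^2\le C\lambda s_J^2$. Take the chart \eqref{eq:chart} for $B(y,r)$ and a fat simplex with $x_0=y$ and $A_0=0$, in which $x_i$, $1\le i\le l$, is the point at distance $r/20$ from $y$ on a minimal geodesic to $a_i$. The unit vectors $v_i=A_i/|A_i|$ are nearly orthonormal. Fix $i$ and write $a,a',v$ for $a_i,a_i',v_i$.

\emph{The chart is almost invariant along $v$.}
Put $u(z)=|ay|-|az|$. At each point of $B(y,3r)$, the angle between $a$ and $a'$ is at least $\pi-C\eta$. Hence $|a\,\cdot|+|a'\cdot|$ is $C\eta$-Lipschitz there, and $\angle azz'+\angle a'zz'\le\pi+C\eta$. Comparison for these two angles gives
\[
|zz'|\cos\angle azz'=u(z')-u(z)+O(\eta r).
\]
For $0\le t\le r/20$, let $T_tz$ be the point at distance $t|az|/|ay|$ from $z$ on a minimal geodesic to $a$. Hinge comparison at $z$ and at $T_tz$ gives the two inequalities in
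\[
|(T_tz)\,z'|^2=|zz'|^2+2t(u(z)-u(z'))+t^2+O(\eta r^2).
\]
Use this first with $z=y$ and $t=r/20$, then with $z'$ a vertex of the simplex, and then in general. By \eqref{eq:chart} we obtain in turn
\begin{gather}
\langle F,v\rangle=u+O(\eta r),\qquad F(T_tz)=Fz+tv+O(\eta r),\label{eq:shift}\\
h(z+tv,z')=h(z,z')+O(\eta r^2).\label{eq:hshift}
\end{gather}
By triangle comparison, $T_t$ multiplies distances by at least $1-C\eta$. So $\int f\circ T_t\,d\Hn\le(1+C\eta)\int f\,d\Hn$ for $f\ge0$. The same argument with $a'$ treats translation by $-tv$. Thus, at any scale $s_j$ with $J-2k\le j\le J$,
\begin{equation}\label{eq:mshift}
\int f(z+tv)\,d\Hn(z)=\int f\,d\Hn+O(\lambda)
\end{equation}
for bounded $t$ and $C$-Lipschitz functions $f$ supported in $B(0,50)$.

\emph{The construction inherits this invariance.}
Regard $E_j=E_j(b,z)$ and $\mu^j=\mu^j_b$ as functions of $b=b_{j-1}$, and put $B_j=b_j\circ b_{j-1}^{-1}$. At scale $s_j$, let
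\[
\zeta_j=\sup|E_j(b+tv,z+tv)-E_j(b,z)|,
\]
the supremum being over $b,b+tv\in B(0,20)$ and $z\in B(b,10)$. By \eqref{eq:mshift}, the measure $\mu^j_{b+tv}$ and the translate of $\mu^j_b$ by $tv$ agree up to $O(\zeta_j+\lambda)$ on functions of bounded Lipschitz norm. In particular
\[
B_j(b+tv)=B_j(b)+tv+O(\zeta_j+\lambda).
\]
The function $h$ has size and Lipschitz constant $O(\delta)$. So \eqref{eq:E} and \eqref{eq:hshift} give
\[
E_{j+1}(B_j(b+tv),z+tv)-E_{j+1}(B_j(b),z)=O(\delta\zeta_j+\lambda).
\]
Since $\pa_bE_{j+1}=O(\delta)$, it follows that $\zeta_{j+1}\le C\delta\zeta_j+C\lambda$. We may assume $C\delta\le2^{-5}$. Then $\zeta_j\le C\lambda$ for $j\ge J-k$.

For these $j$, the functions $B_j(b)-b$ and $\iint h\,d\mu_b^jd\mu_{b'}^j$ change by $O(\lambda)$ when $b$ alone is replaced by $b+tv$. They are bounded in $C^{10}$. By the interpolation inequality, their derivatives in the direction $v$ are $O(\lambda^{1/2})$ in $C^3$. In particular, by \eqref{eq:H}, $H_j(v,\cdot)$ and $\pa_vH_j$ are $O(\lambda^{1/2})$ in $C^2$ and $C^1$ respectively.

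\emph{Conclusion.}
Let $V$ be the constant field $v$ in the coordinate $b_J$. Passing from $b_j$ to $b_J$ multiplies the errors by at most $C^{J-j}$. So for $J-k<j\le J$, at $p$ and at scale $s_J$, the $2$-jets of
\[
Vb_j-v,\qquad \hat g_j(V,\cdot)-d\langle v,b_j\rangle
\]
and the $1$-jet of $\mathcal L_V\hat g_j$ are $O(C^{J-j}\lambda^{1/2})$. We have
\[
g_J=\sum_{j>J-k}\omega_j\hat g_j+w^kg_{J-k},
\]
and the $2$-jet of the last term is $O((Cw)^k)$. We require $Cw\le1/2$. Then the $1$-jets of $\mathcal L_Vg_J$ and $d(g_J(V,\cdot))$ are $O(\eta^{1/10})$. These tensors are twice the symmetric and skew parts of $\nabla V$. Hence $\nabla^2V=O(\eta^{1/10})$ at $p$, and (1) follows by letting $i$ vary.

The same estimates give $|V|=1+O(\eta^{1/10})$ and
\[
g_J(V,\cdot)=\sum_{j>J-k}\omega_j\,d\langle v,b_j\rangle+O(\eta^{1/10}).
\]
By \eqref{eq:shift}, we may replace $\langle v,b_j\rangle$ here by $\int u\,d\mu^j$. This proves (2).
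\end{proof}

The next lemma combines Perelman's observation that distance functions are differences of convex functions in distance coordinates \cite{Per} with a quantitative estimate of the singular set of a convex function (cf.\ \cite{AAC}).

\begin{lem}\label{lem:sparse}
For small $R$, every point of $U$ outside a set of measure $C_XR^{5/2}$ is $(n-2,\eta,R/2)$-split, where $\eta=C_XR^{1/(12(n+1))}$.
\end{lem}

\begin{proof}
It suffices to work near the barycenter of a nearly regular fat simplex, in the chart \eqref{eq:chart} at scale $r_0$. The function $\varphi=h(\cdot,x_0)$ is $C\delta$-Lipschitz. Let $z,z'$ have coordinate midpoint $y$ and a midpoint $m$ in $X$. Apply \eqref{eq:median} to $z,z',x_i$, choosing $i$ with $\langle m-y,A_i-y\rangle\ge c|m-y|$. By \eqref{eq:chart}, this gives
\[
c|m-y|\le\varphi(y)-\tfrac12\varphi(z)-\tfrac12\varphi(z')+C|z-z'|^2 .
\]
So for a suitable $C$, the Lipschitz function $u(z)=C|z|^2-\varphi(z)$ is convex, and
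\begin{equation}\label{eq:excess}
|zy|+|yz'|-|zz'|\le C\bigl(u(z)+u(z')-2u(y)\bigr).
\end{equation}

Let $u_R$ be its mollification at scale $R$, with a kernel positive on the closed ball of radius $2R$. The map $\mathrm{id}+\nabla u_R$ is injective and bounded, so $\int\det(I+\nabla^2u_R)\le C$. Hence the third largest eigenvalue of $\nabla^2u_R$ is at most $R^{-5/6}$ outside a set of measure $CR^{5/2}$.

At such a point $y$, there are $n-2$ orthonormal vectors $v$ for which the measure $\pa_v^2u$ has mass at most $CR^{n-5/6}$ on $B(y,2R)$. The nonnegative Lipschitz function
\[
D(z)=u(z+Rv)+u(z-Rv)-2u(z)
\]
then has integral at most $CR^{n+7/6}$ over $B(y,R)$. Thus $D(y)^{n+1}\le CR^{n+7/6}$. By \eqref{eq:excess}, the points $y\pm Rv$ form the required strainer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Put $v_j=(\kappa-\underline K_{g_j})_+$ and $c_1=1/(200(n+1))$. For large $j$, apply Lemma \ref{lem:sparse} with $R=s_j^{9/10}$, and let $Y_j$ be the exceptional set. Then $\Hn(Y_j)\le C_Xs_j^{9/4}$.

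Let $y\notin Y_j$ and $|py|\le s_j$. By Lemma \ref{lem:split}(1), the curvature tensor of $g_j$ at $p$ is within $C_Xs_j^{c_1-2}$ of that of the product of $\R^{n-2}$ and a surface. The curvature of the surface is half the scalar curvature, up to the same error. By part (3) of the theorem, we get
\[
v_j(p)\le C_Xs_j^{c_1-2}.
\]
On the other hand, \eqref{eq:one} and \eqref{eq:mix} give
\[
v_j(p)\le wv_{j-1}(p)+C\alpha_j(y)^{1.1}s_j^{-2}
\]
for every $y$ with $|py|\le s_j$. Since $\min\{\alpha^{1.1},s^{c_1}\}\le\alpha s^{c_1/11}$, for all such $y$ we have
\[
v_j(p)\le wv_{j-1}(p)+W_j(y),\qquad
W_j=C_Xs_j^{-2}\bigl(s_j^{c_1/11}\alpha_j+\mathbf 1_{Y_j}\bigr).
\]
Take $\beta=c_1/22$ in Lemma \ref{lem:mean}. Then $\int W_j\,d\Hn\le C_Xs_j^\beta$, while $W_j\le C_Xs_j^{-2}$. Hence $\|W_j\|_{L^q}\to0$ for $q=1+\beta/4$.

Cover $\overline U$ by finitely many fixed $C\delta$-charts. In each of them, by Lemma \ref{lem:tower} and \eqref{eq:jets}, the map $p\mapsto y=F^{-1}b_J(p)$ is a locally $(1+C\delta)$-bi-Lipschitz embedding from $g_J$ to $X$, with $|py|\le s_J$. Use this $y$ in the recursion for all large $j\le J$. We obtain
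\[
\|v_J\|_{L^q(U,g_J)}\le C_Xw^J+C_X\sum_{j\le J}w^{J-j}\|W_j\|_{L^q}\longrightarrow0 .\qedhere
\]
\end{proof}

\section{Proofs of the convergence and Corollary \ref{cor:psc}}\label{sec:conv}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
The embeddings are the maps $F^{-1}b_J$ just used. They show that the distances $d_J$ of $g_J$ and $d$ of $X$ satisfy $d_J\le2d+Cs_J$ and $d\le2d_J+Cs_J$ locally. So it is enough to prove pointwise convergence for nearby points $x,x'$.

By Lemma \ref{lem:tower}(2) and \eqref{eq:jets},
\[
d_J(y,y')\le|yy'|+C\alpha_J(y)s_J\quad\text{if }|yy'|\le s_J/2.
\]
Subdivide a minimal geodesic $zz'$ and average over the position of the subdivision. This gives
\[
d_J(z,z')\le|zz'|+C\int_{zz'}\alpha_J+Cs_J.
\]
For fixed $r>0$, volume comparison and Lemma \ref{lem:mean} show that the mean of the integral over $(z,z')\in B(x,r)\times B(x',r)$ tends to zero. Letting $r\to0$, we get $\limsup d_J(x,x')\le|xx'|$.

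Conversely, suppose that $d_J(x,x')\to\ell$ along a subsequence. We may assume that minimal $g_J$-geodesics $\sigma_J:[0,1]\to U$ from $x$ to $x'$ converge uniformly to a $2\ell$-Lipschitz curve $\sigma$ in $X$. By \cite{Kir}, for almost every $t$ the metric speed $m=m(t)$ satisfies
\[
|\sigma(t_1)\sigma(t_2)|=m|t_1-t_2|+o(|t_1-t|+|t_2-t|).
\]
Fix such a $t$ with $m>0$, and a small $\eta$. For small $r$, the pair $\sigma(t\pm r)$ makes every point of $B(\sigma(t),\eta^3mr)$ a $(1,\eta,mr/2)$-split point. Put $r'=\eta^3mr/(4\ell)$. Integrate Lemma \ref{lem:split}(2), with $a_1=\sigma(t+r)$, along $\sigma_J|_{[t,t+r']}$ and let $J\to\infty$. We obtain
\[
(1-w^k)(mr'+o(r))\le(1+C\eta^{1/10})\ell r'.
\]
Letting $r\to0$ and then $\eta\to0$ gives $m\le\ell$. Hence $|xx'|\le\ell$.

Finally, let $\Omega_J$ be the volume of a Euclidean ball of radius $s_J/2$. For $|py|\le s_J/2$, both $\vol_{g_J}B(y,s_J/2)$ and $\Hn(B(p,s_J/2))$ equal $\Omega_J(1+O(\alpha_J(y)))$, the balls being those of $X$. By Fubini's theorem, for $f\in C_c(U)$,
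\[
\int f\,d\vol_{g_J}=\int f\,(1+O(\alpha_J))\,d\Hn+o(1).
\]
Lemma \ref{lem:mean} now gives the convergence of volumes. This completes the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:psc}]
Take $U=X$. If $\kappa>0$, then $\Sc_{g_j}>0$ for large $j$, and the vanishing statements are the theorems of Lichnerowicz and Hitchin (see \cite{LM}). If $\kappa\le0$, H\"older's inequality shows that the Yamabe constant of $g_j$ is at least
\[
\bigl(n(n-1)\kappa-|\eta_j|\bigr)\vol_{g_j}(X)^{2/n}.
\]
Let $j\to\infty$.
\end{proof}

\section{Further problems}

The main question left open is whether the metrics in Theorem \ref{thm:main} can be chosen with $\underline K_{g_j}\ge\kappa-\eta_j$ everywhere. It would also be interesting to allow edges of codimension two with arbitrary cone angle, and to find the best exponent $q$.

\begin{thebibliography}{FIKLN}

\bibitem[AAC]{AAC} G.~Alberti, L.~Ambrosio and P.~Cannarsa, On the singularities of convex functions, Manuscripta Math. 76 (1992), 421--435.

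\bibitem[BGP]{BGP} Yu.~Burago, M.~Gromov and G.~Perelman, A.~D.~Alexandrov spaces with curvature bounded below, Russian Math. Surveys 47 (1992), no.~2, 1--58.

\bibitem[CC]{CC} J.~Cheeger and T.~H.~Colding, On the structure of spaces with Ricci curvature bounded below I, J. Differential Geom. 46 (1997), 406--480.

\bibitem[EKOV]{EKOV} D.~Er\"os, M.~Kunzinger, A.~Ohanyan and A.~Vardabasso, Distributional sectional curvature bounds for Riemannian metrics of low regularity, arXiv:2503.17337.

\bibitem[FIKLN]{FIKLN} C.~Fefferman, S.~Ivanov, Y.~Kurylev, M.~Lassas and H.~Narayanan, Reconstruction and interpolation of manifolds I: The geometric Whitney problem, Found. Comput. Math. 20 (2020), 1035--1133.

\bibitem[FMY]{FMY} T.~Fujioka, A.~Mitsuishi and T.~Yamaguchi, Lipschitz homotopy convergence of Alexandrov spaces II, arXiv:2304.12515.

\bibitem[Kap]{Kap} V.~Kapovitch, Regularity of limits of noncollapsing sequences of manifolds, Geom. Funct. Anal. 12 (2002), 121--137.

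\bibitem[Kir]{Kir} B.~Kirchheim, Rectifiable metric spaces: local structure and regularity of the Hausdorff measure, Proc. Amer. Math. Soc. 121 (1994), 113--123.

\bibitem[KMS]{KMS} K.~Kuwae, Y.~Machigashira and T.~Shioya, Sobolev spaces, Laplacian, and heat kernel on Alexandrov spaces, Math. Z. 238 (2001), 269--316.

\bibitem[LM]{LM} H.~B.~Lawson and M.-L.~Michelsohn, Spin Geometry, Princeton University Press, 1989.

\bibitem[Leb]{Leb} N.~Lebedeva, Compactness and bi-Lipschitz stability of Alexandrov spaces, arXiv:2612.29362.

\bibitem[LMPS]{L MPS} N.~Lebedeva, V.~Matveev, A.~Petrunin and V.~Shevchishin, Smoothing 3-dimensional polyhedral spaces, arXiv:1411.0307.

\bibitem[LP]{LP} N.~Lebedeva and A.~Petrunin, Curvature tensor of smoothable Alexandrov spaces, arXiv:2202.13420.

\bibitem[MY]{MY} A.~Mitsuishi and T.~Yamaguchi, Lipschitz homotopy convergence of Alexandrov spaces, arXiv:1704.08789.

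\bibitem[Nik]{Nik} I.~G.~Nikolaev, Bounded curvature closure of the set of compact Riemannian manifolds, Bull. Amer. Math. Soc. 24 (1991), 171--177.

\bibitem[OAI]{OAI} OpenAI, Gigli's distributional curvature characterization of Alexandrov spaces, preprint (2026), github.com/openai/math.

\bibitem[Per]{Per} G.~Perelman, DC structure on Alexandrov space, preprint.

\bibitem[Pet1]{Pet1} A.~Petrunin, Parallel transportation for Alexandrov space with curvature bounded below, Geom. Funct. Anal. 8 (1998), 123--148.

\bibitem[Pet2]{Pet2} A.~Petrunin, Semiconcave functions in Alexandrov's geometry, arXiv:1304.0292.

\bibitem[Sch]{Sch} I.~J.~Schoenberg, Metric spaces and positive definite functions, Trans. Amer. Math. Soc. 44 (1938), 522--536.

\end{thebibliography}

\end{document}
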